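\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Grothendieck pairs with finite classifying spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We answer Grothendieck's problem on profinite completions in the negative for groups with finite classifying spaces. We construct an infinite chain of local isometries of compact non-positively curved square complexes whose fundamental groups are residually finite and pairwise non-commensurable, although every map induces an isomorphism of profinite completions. We also construct a residually finite group with a finite classifying space that has a non-surjective endomorphism inducing an automorphism of its completion.
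\end{abstract}

\section{Introduction}

A residually finite group $G$ embeds in its profinite completion $\widehat G$, and one would like to know how much of $G$ can be recovered from there.

One of the oldest forms of this problem concerns homomorphisms. In 1970 Grothendieck \cite{G} proved that if a homomorphism $u:P\to G$ of finitely generated groups induces an isomorphism $\widehat u:\widehat P\to\widehat G$, then $P$ and $G$ have the same finite dimensional representation theory. He asked the following.

\begin{question}[A. Grothendieck]\label{q1}
Let $u:P\to G$ be a homomorphism of finitely presented residually finite groups such that $\widehat u$ is an isomorphism. Is $u$ an isomorphism?
\end{question}

Such a $u$ is always injective. One calls $P<G$ a \emph{Grothendieck pair} if both groups are finitely generated and residually finite, $P\neq G$, and the inclusion induces an isomorphism $\widehat P\to \widehat G$. The first pairs were found by Platonov and Tavgen' \cite{PT}, and others by Bass and Lubotzky \cite{BL} and Pyber \cite{P}; see \cite{FF,NB} for recent work. Bridson and Grunewald \cite{BG} answered Question \ref{q1} with a finitely presented pair. Bridson \cite{B} then found a finitely presented $G$ that forms a pair with infinitely many non-isomorphic finitely presented subgroups, so that its \emph{strong genus} (cf. \cite{GZ}) is infinite. In the other direction, the larger group of a pair cannot be subgroup separable, a 3-manifold group \cite{Su}, or an ascending HNN-extension of a finitely generated free group \cite{JL}.

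The smaller groups in \cite{BG,B} are fibre products, and the construction does not provide finite classifying spaces for them. Recall that a group is of \emph{type $F$} if it is the fundamental group of a finite aspherical complex. To our knowledge the following form of the problem has remained open, even with type $F$ weakened to type $FP_\infty$.

\begin{question}\label{q2}
Does Question \ref{q1} have a positive answer for groups of type $F$? Equivalently, must a map of finite aspherical complexes with residually finite fundamental groups be a homotopy equivalence if it induces an isomorphism of the profinite completions of these groups?
\end{question}

We show that the answer is negative, already for local isometries of non-positively curved $2$-complexes.

\begin{thm}\label{main}
There are compact connected non-positively curved square complexes $X_n$ and local isometries
$$\cdots\longrightarrow X_2\longrightarrow X_1\longrightarrow X_0$$
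such that the groups $G_n=\pi_1(X_n)$ have the following properties.
\begin{enumerate}
\item[(i)] Each $G_n$ is residually finite.
\item[(ii)] Each map $G_{n+1}\to G_n$ induces an isomorphism $\widehat G_{n+1}\to\widehat G_n$.
\item[(iii)] If $m\neq n$, then $G_m$ and $G_n$ are not commensurable.
\end{enumerate}
\end{thm}

The dimension is optimal, since free groups are subgroup separable. Also $X_0$ could not be taken virtually special, since $G_1$ would then be a virtual retract of $G_0$ by \cite{HW}, and so closed in the profinite topology. The theorem strengthens the result of \cite{B} as follows.

\begin{cor}\label{genus}
There is a group with a finite $2$-dimensional classifying space whose strong genus contains infinitely many groups with finite $2$-dimensional classifying spaces. Their Euler characteristics tend to $+\infty$ and their deficiencies tend to $-\infty$.
\end{cor}

If the isomorphism of completions is not required to come from a homomorphism, examples of type $F$ are known. There are arithmetic groups with the same completion and different $\ell^2$-Betti numbers or Euler characteristics \cite{KS,KKRS}, and we recall that Piwek obtained infinite families from semidirect products with free groups.

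The two groups of a Grothendieck pair of type $F$ can even be isomorphic.

\begin{thm}\label{endo}
There is a residually finite group $G$ of type $F$ with an injective, non-surjective endomorphism that induces an automorphism of $\widehat G$.
\end{thm}

Finally, the smaller group can be a manifold group.

\begin{cor}\label{manifold}
There is a Grothendieck pair $P<G$ in which $P$ is the fundamental group of a closed aspherical $4$-manifold and $G$ is of type $F$.
\end{cor}

Our starting point is the method of de Bessa, Porto and Zalesskii \cite{BPZ}. They view the completion of a graph of groups as the profinite graph of groups formed by the closures of the vertex groups, and they recognise the vertex groups by a fixed point property of their completions. Their edge groups are finite, so the closure of a vertex group is its full completion. The same is true in the subgroup separable setting of \cite{JSZ}.

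We apply both steps to amalgams $A*_CB$ with $C$ infinite, chosen so that the closure of $A$ is a proper quotient of $\widehat A$. The group $A$ has congruence quotients at the prime $3$, while $3$ is inverted in $B$. Since $A$ and $B$ share $C$, these quotients of $A$ do not extend to the amalgam. Hence $A$ can be replaced by a suitable congruence subgroup of $3$-power level without changing the completion. The fixed point argument then distinguishes the resulting groups.

Amalgamation has long been used to destroy finite quotients, for instance in \cite{H,BM}, but there residual finiteness is destroyed too. Here it survives because $C$ comes from an algebraic group that is compact over $\Q_3$. Inverting $3$ does not enlarge $C$, and so $C$ is closed in $B$.

Section 2 collects the facts on square complexes and arithmetic groups that we quote. Section 3 adapts the method of \cite{BPZ} to amalgams of subgroups of a profinite group. The examples are built, and the results above proved, in Section 4.

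\bigskip
We follow \cite{RZ} for profinite groups, \cite{S} for amalgams and trees, and \cite{PR} for algebraic groups. A bar denotes closure, and $\amalg$ with a subscript denotes a pushout of profinite groups. The letter $\ell$ always stands for a prime. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. A group is \emph{FAb} if all its subgroups of finite index have finite abelianization.

\section{Preliminary Results}

A square complex is \emph{non-positively curved} if the links of its vertices contain no cycles of length less than $4$. Such a complex is aspherical. A combinatorial map of such complexes is a \emph{local isometry} if it embeds each link as a full subgraph of the corresponding link (see \cite[Chapters II.4 and II.5]{BH} and \cite{HW}).

In the rest of this section $\bG\leq \GL_d$ is an absolutely almost simple, simply connected algebraic group over $\Q$.

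\begin{deff}
A level for $\bG$ is a family of compact open subgroups $K_\ell\leq\bG(\Q_\ell)$, one for each prime, with $K_\ell=\bG(\Q_\ell)\cap\GL_d(\Z_\ell)$ for almost all $\ell$. Given a level and a finite set $S$ of primes, put
$$\Lambda_S=\{g\in\bG(\Q)\mid g\in K_\ell \text{ for all }\ell\notin S\},\qquad
\bG_S=\bG(\R)\times\prod_{\ell\in S}\bG(\Q_\ell).$$
\end{deff}

The group $\Lambda_S$ is $S$-arithmetic. We need the compactness criterion, strong approximation and two cases of the congruence subgroup property.

\begin{thm}[{\cite[Theorems 5.7 and 7.12]{PR}}]\label{approx}
\begin{enumerate}
\item[(i)] If $\bG$ is anisotropic over $\Q$, then $\Lambda_S$ is a discrete cocompact subgroup of $\bG_S$.
\item[(ii)] If $\bG_S$ is not compact, then $\Lambda_S$ is dense in $\prod_{\ell\notin S}K_\ell$.
\end{enumerate}
\end{thm}

\begin{thm}\label{csp}
The natural map $\widehat{\Lambda_S}\to\prod_{\ell\notin S}K_\ell$ is an isomorphism in each of the following cases:
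\begin{enumerate}
\item[(i)] $\bG=\SL_n$ with $n\geq 3$;
\item[(ii)] $\bG=\Spin(f)$ for a non-degenerate rational quadratic form $f$ in five variables, and $|S|\geq 2$.
\end{enumerate}
\end{thm}

Case (i) is in \cite{BMS}. In case (ii) the form is isotropic over every $\Q_\ell$, so the $S$-rank of $\bG$ is at least $2$. The congruence kernel is then central, by work of Kneser \cite{K}, Rapinchuk and Tomanov (see \cite[Section 9.5]{PR}). As $\bG(\Q)$ is perfect (see \cite[Section 9.1]{PR}), this kernel is dual to the metaplectic kernel. The latter is trivial by the main theorem of \cite{PrR}, because $S$ contains a prime at which $\bG$ is isotropic.

\begin{lem}\label{lie}
A compact subgroup $N$ of $\bG(\Q_\ell)$ that is normalized by an open subgroup is either open or central. In particular, $V/\overline{[V,V]}$ is finite for every compact open subgroup $V$.
\end{lem}

\begin{proof}
The group $N$ is an $\ell$-adic Lie subgroup, and its Lie algebra is an ideal of the simple Lie algebra of $\bG(\Q_\ell)$. So $N$ is open or finite. If it is finite, it is centralized by an open subgroup. Open subgroups are Zariski dense, so $N$ is central. Finally, $V$ is Zariski dense and hence not nilpotent, so $\overline{[V,V]}$ is not central.
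\end{proof}

\begin{lem}\label{types}
In case (ii) of Theorem \ref{csp}, let $\Delta$ be a finitely generated subgroup of finite index in $\Lambda_S$. Then
\begin{enumerate}
\item[(i)] $\Delta$ is FAb;
\item[(ii)] $\widehat\Delta$ has a non-trivial closed normal pro-$3$ subgroup if and only if $3\notin S$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\widehat\Delta$ is open in $\prod_{\ell\notin S}K_\ell$. So it contains, with finite index, a product $\prod V_\ell$ of open subgroups $V_\ell\leq K_\ell$.

(i) Since $\widehat\Z$ is torsion free, a continuous homomorphism $\widehat\Delta\to\widehat\Z$ kills each $V_\ell$ by Lemma \ref{lie}. It therefore has finite image and is trivial. Thus $\Delta$ does not map onto $\Z$, and the same applies to its subgroups of finite index.

(ii) If $3\notin S$, intersect $\widehat\Delta$ with an open normal pro-$3$ subgroup of $K_3$. Suppose that $3\in S$ and let $N$ be a closed normal pro-$3$ subgroup of $\widehat\Delta$. For $\ell\notin S$ the group $K_\ell$ is virtually pro-$\ell$, so the projection of $N$ to $K_\ell$ is finite. By Lemma \ref{lie} it lies in the centre $\{\pm1\}$ of $\bG$, and so it is trivial.
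\end{proof}

\section{$\Omega$-amalgams}

Throughout this section $\Omega$ is a profinite group. Its abstract subgroups are given the induced topology, and closures are taken in $\Omega$.

\begin{deff}\label{omega}
Let $A,B$ be abstract subgroups of $\Omega$ and let $C\leq A\cap B$. The abstract amalgamated free product $G=A*_CB$ is called an $\Omega$-amalgam if
\begin{enumerate}
\item[(a)] $\overline C\cap A=C=\overline C\cap B$;
\item[(b)] every homomorphism from $G$ to a finite group is continuous on $A$ and on $B$.
\end{enumerate}
\end{deff}

Part (i) of the next proposition is a case of Baumslag's criterion \cite{Bau}. Part (ii) plays the role that \cite[Proposition 3.1]{BPZ} plays for finite edge groups: a condition on the finite quotients of a subgroup forces it to fix a vertex.

\begin{prop}\label{basic}
Let $G=A*_CB$ be an $\Omega$-amalgam. Then
\begin{enumerate}
\item[(i)] $G$ is residually finite;
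\item[(ii)] every finitely generated FAb subgroup of $G$ fixes a vertex of the Bass--Serre tree of $G$;
\item[(iii)] the natural map $\widehat G\to\overline A\amalg_{\overline C}\overline B$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
For an open normal subgroup $N$ of $\Omega$ consider the quotient
$$G_N=(AN/N)*_{CN/N}(BN/N)$$
of $G$. It is an amalgam of finite groups, hence virtually free and residually finite. By (a), an element of $A\setminus C$ or of $B\setminus C$ lies outside $CN$ for all small enough $N$. So any given reduced word of $G$ maps to a reduced word of the same length in $G_N$ when $N$ is small. A non-trivial element of $C$ also survives when $N$ is small. This proves (i).

An element that fixes no vertex is conjugate to a cyclically reduced word of length at least $2$. By the above it has infinite order in some $G_N$. But a finitely generated FAb subgroup has finite image in every virtually free group. So each of its elements fixes a vertex, and (ii) follows from \cite[I.6.5, Corollary 3]{S}.

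By (b), a homomorphism from $G$ to a finite group extends continuously to $\overline A$ and to $\overline B$. The two extensions agree on $C$, hence on $\overline C$. So the homomorphism factors through $\overline A\amalg_{\overline C}\overline B$, and the map in (iii) is injective. It is surjective because the image of $G$ is dense.
\end{proof}

\begin{cor}\label{pair}
Let $P=A'*_CB'$ and $G=A*_CB$ be finitely generated $\Omega$-amalgams, where $A'$ is a dense proper subgroup of $A$ and $B'$ is a dense subgroup of $B$. Then $P<G$ is a Grothendieck pair.
\end{cor}

\begin{proof}
Reduced words of $P$ are reduced in $G$. So $P$ embeds in $G$ and $P\cap A=A'\neq A$. Now apply Proposition \ref{basic} (i) and (iii).
\end{proof}

Next we carry the argument of \cite[Propositions 3.2 and 3.3]{BPZ} over to $\Omega$-amalgams and their subgroups of finite index.

\begin{prop}\label{vertices}
Let $G,G'$ be $\Omega$-amalgams with Bass--Serre trees $T,T'$. Suppose that their vertex groups are infinite, finitely generated and FAb, and that their edge groups are free. Let $\psi:P\to P'$ be an isomorphism between subgroups of finite index in $G$ and $G'$. Then there is a $\psi$-equivariant bijection $\varphi:V(T)\to V(T')$ with $\psi(P_v)=P'_{\varphi(v)}$ for all $v\in V(T)$.
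\end{prop}

\begin{proof}
Each stabilizer $P_v$ is infinite, finitely generated and FAb. In particular it is not free, so neither $P_v$ nor $\psi(P_v)$ fixes an edge. By Proposition \ref{basic} (ii), $\psi(P_v)$ fixes a vertex $\varphi(v)$ of $T'$, and this vertex is unique. Uniqueness makes $\varphi$ equivariant.

In the same way $\psi^{-1}$ gives a map $\varphi':V(T')\to V(T)$, and
$$P_v\leq\psi^{-1}(P'_{\varphi(v)})\leq P_{\varphi'\varphi(v)}.$$
Since $P_v$ fixes only one vertex, $\varphi'\varphi(v)=v$ and both inclusions are equalities. By symmetry $\varphi\varphi'$ is the identity too.
\end{proof}

\section{Constructing Grothendieck pairs}

Consider the positive definite rational quadratic forms
$$h=x_1^2+x_2^2+21x_3^2,\qquad f=h+43x_4^2+21\cdot43\,x_5^2,$$
and the groups $\bH=\Spin(h)\leq\bG=\Spin(f)$. Fix a rational embedding $\bG\leq\GL_d$ and write $H_\ell=\bH(\Q_\ell)$. Spinor groups of quinary forms were used in the study of profinite completions by Kammeyer and Sauer \cite{KS}.

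\begin{lem}\label{forms}
The group $\bG$ has rank $1$ over $\Q_3$, $\Q_7$ and $\Q_{43}$. The groups $H_3$ and $H_7$ are compact, and $H_{43}\cong\SL_2(\Q_{43})$.
\end{lem}

\begin{proof}
The rank of a spinor group is the Witt index of the form. Let $\ell\in\{3,7,43\}$ and write $f=f'\perp\ell f''$, where $f',f''$ are diagonal with coefficients prime to $\ell$. By Springer's theorem the Witt index of $f$ over $\Q_\ell$ is the sum of the Witt indices of $f'$ and $f''$ modulo $\ell$.

In each case $f'$ is ternary, so it contributes $1$. The form $f''$ is a multiple of $x^2+43y^2$ for $\ell=3,7$, and is $x^2+21y^2$ for $\ell=43$. We have $43\equiv1\pmod{21}$ and $21\equiv 8^2\pmod{43}$. So modulo $\ell$ the form $f''$ is equivalent to a multiple of $x^2+y^2$, which is anisotropic because $\ell\equiv3\pmod 4$.

The same theorem shows that $h$ is anisotropic over $\Q_3$ and $\Q_7$ and isotropic over $\Q_{43}$.
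\end{proof}

\begin{deff}
Let $\ell\in\{3,7\}$. A compact open subgroup $U$ of $\bG(\Q_\ell)$ is called tight if $H_\ell\leq U$ and every continuous homomorphism from $U$ to a finite group that kills $H_\ell$ is trivial.
\end{deff}

\begin{lem}\label{tight}
For $\ell\in\{3,7\}$ the group $\bG(\Q_\ell)$ contains an infinite strictly descending chain of tight subgroups.
\end{lem}

\begin{proof}
Being compact, $H_\ell$ preserves a $\Z_\ell$-lattice $L$ in $\Q_\ell^d$. For $k\geq1$ let $V_k$ consist of the elements of $\bG(\Q_\ell)$ that preserve $L$ and act trivially on $L/\ell^kL$. These are open pro-$\ell$ subgroups normalized by $H_\ell$, and they form a base of neighbourhoods of $1$.

Let $e_1,e_2$ be the first two basis vectors and put $\iota=e_1e_2$ in the Clifford algebra. Then $\iota\in\bH(\Q)$ and $\iota^2=-1$. So $\iota$ has order $4$ and is not central in $\bG$. Let $N_k$ be the closed subgroup generated by the $V_k$-conjugates of $\iota$, and let $U(k)$ be the closed subgroup generated by $H_\ell$ and $N_k$. Both lie in the compact group $H_\ell V_k$. By Lemma \ref{lie}, $N_k$ is open, and hence so is $U(k)$.

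Let $\theta$ be a continuous homomorphism from $U(k)$ to a finite group that kills $H_\ell$. Since $U(k)=H_\ell\,(U(k)\cap V_k)$, the image of $\theta$ is an $\ell$-group. As $\ell$ is odd, $\theta$ kills all elements of order $4$. So it kills $N_k$ and is trivial. Thus $U(k)$ is tight.

The groups $U(k)$ descend, and their intersection is $\bigcap_kH_\ell V_k=H_\ell$, which is not open. So a subsequence descends strictly.
\end{proof}

Fix tight subgroups $U_0>U_1>U_2>\cdots$ of $\bG(\Q_3)$. Choose a level for $\bG$ in which $K_3=U_0$, the group $K_7$ is tight and the group $K_5$ is torsion free. Define
$$\Lambda=\Lambda_{\{3,7,43\}},\qquad A_n=\Lambda_{\{7,43\}}\cap U_n,\qquad B=\Lambda_{\{3,43\}},\qquad C=\Lambda\cap\bH(\Q).$$
These groups embed in $K_5$, so they are torsion free. We regard them as subgroups of
$$\Omega=\prod_{\ell\neq3,7,43}K_\ell .$$
By Theorem \ref{csp} (ii),
\begin{equation}\label{completions}
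\widehat A_n=U_n\times\Omega,\qquad\widehat B=K_7\times\Omega,\qquad\widehat\Lambda=\Omega.
\end{equation}
In particular $A_n$ and $B$ are dense in $\Omega$, and $[A_0:A_n]=[U_0:U_n]$.

Every element of $\bH(\Q)$ lies in $H_3\leq U_n$ and in $H_7\leq K_7$. Hence $C\leq A_n\cap B$ for all $n$. For the same reason, $C$ is the group attached to $\bH$, the level $(H_\ell\cap K_\ell)$ and the set $S=\{43\}$. Put
$$G_n=A_n*_CB.$$

\begin{prop}\label{deletion}
Each $G_n$ is an $\Omega$-amalgam. Consequently $\widehat G_n=\Omega\amalg_{\overline C}\Omega$.
\end{prop}

\begin{proof}
Let $g\in\overline C\cap\Lambda$. Looking at the coordinate $\ell=5$ we get $g\in H_5\cap\bG(\Q)=\bH(\Q)$. Thus $\overline C\cap\Lambda=C$. Since $A_n,B\leq\Lambda$, condition (a) of Definition \ref{omega} holds.

Let $\theta:G_n\to Q$ be a homomorphism to a finite group. By (\ref{completions}) its restrictions to $A_n$ and $B$ extend to continuous homomorphisms
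$$\alpha:U_n\times\Omega\to Q,\qquad\beta:K_7\times\Omega\to Q.$$
Since $H_{43}$ is not compact, Theorem \ref{approx} (ii) applies to $\bH$ and $S=\{43\}$. It shows that $C$ is dense in $H_3\times H_7\times\overline C$. The continuous maps $(x,y,z)\mapsto\alpha(x,z)$ and $(x,y,z)\mapsto\beta(y,z)$ on this product both restrict to $\theta$ on $C$. Therefore
$$\alpha(x,z)=\beta(y,z)\qquad\text{for all }x\in H_3,\ y\in H_7,\ z\in\overline C.$$
Taking $y=z=1$ we see that $\alpha$ kills $H_3$, and taking $x=z=1$ that $\beta$ kills $H_7$. By tightness $\alpha$ kills $U_n$ and $\beta$ kills $K_7$. So $\alpha$ and $\beta$ factor through $\Omega$, which is condition (b). The last assertion is Proposition \ref{basic} (iii).
\end{proof}

\begin{prop}\label{complexes}
\begin{enumerate}
\item[(i)] The groups $A_n$ and $B$ are infinite, of type $F$ and of positive Euler characteristic. The group $C$ is free of finite rank.
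\item[(ii)] There are compact non-positively curved square complexes $X_n$ with $\pi_1(X_n)=G_n$, and local isometries $X_{n+1}\to X_n$ inducing the natural maps $G_{n+1}\to G_n$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\ell\in\{3,7,43\}$. By Lemma \ref{forms} the Bruhat--Tits building of $\bG(\Q_\ell)$ is a locally finite tree $T_\ell$ with all valences at least $3$. The group $\bG(\Q_\ell)$ acts on it properly, cocompactly and without inversions (see \cite{T}).

Since $\bG(\R)$ is compact, Theorem \ref{approx} (i) shows that $A_n$ acts properly and cocompactly on $T_7\times T_{43}$, and that $B$ does so on $T_3\times T_{43}$. The groups are torsion free, so the actions are free. Thus
$$Z_n=A_n\backslash(T_7\times T_{43}),\qquad Z=B\backslash(T_3\times T_{43})$$
are compact aspherical square complexes with infinite fundamental groups $A_n$ and $B$. Call an edge \emph{horizontal} if it comes from an edge of $T_{43}$, and \emph{vertical} otherwise. The link of a vertex is the complete bipartite graph on its $a$ horizontal and $b$ vertical half-edges, where $a,b\geq3$. This vertex contributes
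$$1-\frac{a+b}{2}+\frac{ab}{4}=\frac{(a-2)(b-2)}{4}>0$$
to the Euler characteristic.

By Theorem \ref{approx} (i) the group $C$ is a cocompact lattice in $H_{43}\cong\SL_2(\Q_{43})$, so it is infinite and finitely generated. The compact groups $H_3$ and $H_7$ fix vertices $o_3\in T_3$ and $o_7\in T_7$. Since $C$ fixes $o_7$ and acts freely on $T_7\times T_{43}$, it acts freely on $T_{43}$. So $C$ is free.

(ii) Let $T_C$ be the minimal $C$-invariant subtree of $T_{43}$. Then $Y=C\backslash T_C$ is a finite graph. The maps $t\mapsto(o_7,t)$ and $t\mapsto(o_3,t)$ induce immersions of $Y$ into the horizontal subgraphs of $Z_n$ and of $Z$. They realize the inclusions of $C$ in $A_n$ and in $B$. Let
$$X_n=Z_n\cup(Y\times[0,1])\cup Z$$
be their double mapping cylinder. It is a compact connected square complex with fundamental group $G_n$.

Declare the new edges $\{y\}\times[0,1]$ to be vertical. Let $z$ be a vertex of $Z_n$ or of $Z$. Its link in $X_n$ consists of its former link together with one new vertical vertex for each vertex $y$ of $Y$ mapping to $z$. This new vertex is joined to the images of the half-edges of $Y$ at $y$. These images are horizontal, and they are distinct because $Y$ is immersed. So every link is a bipartite graph without multiple edges, and $X_n$ is non-positively curved.

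The covering $Z_{n+1}\to Z_n$ commutes with the maps from $Y$. So it extends by the identity on $Y\times[0,1]$ and $Z$ to a map $X_{n+1}\to X_n$, which induces the natural map of amalgams. At a vertex of $Z$ this map is an isomorphism of links. At a vertex of $Z_{n+1}$ it is an embedding of links, whose image is obtained by deleting some of the new vertices together with their edges. The image is therefore a full subgraph, and the map is a local isometry.
\end{proof}

{\it Proof of Theorem \ref{main}}. Take the complexes and maps of Proposition \ref{complexes}. By Proposition \ref{deletion} and Corollary \ref{pair}, $G_{n+1}<G_n$ is a Grothendieck pair for every $n$. This gives (i) and (ii).

For (iii), let $\psi:P\to P'$ be an isomorphism between subgroups of finite index in $G_m$ and $G_n$. By Proposition \ref{complexes} (i) and Lemma \ref{types} (i) we may apply Proposition \ref{vertices}. It gives an equivariant bijection $\varphi$ between the vertex sets of the two Bass--Serre trees, with $P_v\cong P'_{\varphi(v)}$.

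Say that a vertex has type $B$ if it is a coset of $B$, and type $A$ otherwise. By Lemma \ref{types} (ii), $v$ has type $A$ exactly when $\widehat{P_v}$ has a non-trivial closed normal pro-$3$ subgroup. The same holds for $P'$, so $\varphi$ preserves types.

Let $v$ run over representatives of the $P$-orbits of vertices of one type. The indices $[(G_m)_v:P_v]$ add up to $[G_m:P]$. So the sum of the numbers $\chi(P_v)$ is $[G_m:P]\chi(A_m)$ for type $A$ and $[G_m:P]\chi(B)$ for type $B$. Comparing with $P'$ we obtain
$$[G_m:P]\chi(A_m)=[G_n:P']\chi(A_n),\qquad[G_m:P]\chi(B)=[G_n:P']\chi(B).$$
Since $\chi(B)\neq0$, it follows that $\chi(A_m)=\chi(A_n)$. But $\chi(A_n)=[U_0:U_n]\chi(A_0)$ is strictly increasing in $n$. Hence $m=n$.\qed

\bigskip

{\it Proof of Corollary \ref{genus}}. By Theorem \ref{main} the groups $G_n$ are pairwise non-isomorphic members of the strong genus of $G_0$. We have
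$$\chi(G_n)=[U_0:U_n]\chi(A_0)+\chi(B)-\chi(C)\longrightarrow+\infty.$$
The deficiency of $G_n$ is at most $b_1(G_n)-b_2(G_n)=1-\chi(G_n)$.\qed

\bigskip

The next construction is independent of the preceding one and needs only case (i) of Theorem \ref{csp}. Within its proof we reuse the letters $\bH$, $B$, $C$ and $\Omega$.

\bigskip

{\it Proof of Theorem \ref{endo}}. Let $D$ be the rational quaternion algebra with $i^2=-1$, $j^2=3$ and $ij=-ji$. Let $\cO\cong\Z^4$ be the order with basis $1,i,j,ij$. The reduced norm is
$$(x^2+y^2)-3(z^2+w^2).$$
For $x,y\in\Q_3$ the $3$-adic valuation of $x^2+y^2$ is twice the minimum of the valuations of $x$ and $y$. Hence $D$ is a division algebra, and its elements of norm $1$ have $3$-integral coordinates.

Let $\bH=\SL_1(D)$, embedded in $\SL_4$ by left multiplication on $\cO$. Put
$$B=\ker\big(\SL_4(\Z[1/3])\to\SL_4(\Z/5)\big),\qquad C=B\cap\bH(\Q).$$
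By the preceding paragraph $C\leq\SL_4(\Z)$. The group $B$ is a torsion free $S$-arithmetic subgroup of $\SL_4(\Q)$, so it is of type $F$ by \cite{BS}. By Theorem \ref{approx} (i), $C$ is a torsion free cocompact lattice in $\bH(\R)\cong\SL_2(\R)$, so it is a closed surface group.

For $M\in\{\cO,3\cO\}$ put
$$G(M)=(M\rtimes C)*_CB.$$
The vertex and edge groups are of type $F$, so $G(M)$ is too. We regard them as subgroups of
$$\Omega=\prod_{\ell\neq3}\big(\Z_\ell^4\rtimes\SL_4(\Z_\ell)\big)$$
and claim that $G(M)$ is an $\Omega$-amalgam.

Elements of $\overline C$ have zero translation part, so $\overline C\cap(M\rtimes C)=C$. An element of $\overline C\cap B$ is a rational matrix lying in $\bH(\Q_5)$, so it belongs to $C$. This is condition (a).

Let $\theta$ be a homomorphism from $G(M)$ to a finite group. By Theorem \ref{csp} (i) there is a multiple $m$ of $5$, prime to $3$, such that $\theta$ kills every element of $B$ congruent to $1$ modulo $m$. So $\theta$ is continuous on $B$. Since $\bH(\R)$ is not compact, Theorem \ref{approx} (ii) with $S=\emptyset$ gives $c\in\bH(\Q)\cap\SL_4(\Z)$ with
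$$c\equiv1\pmod m,\qquad c\equiv-1\pmod 3.$$
Then $c\in C$ and $\theta(c)=1$, so conjugation by $c$ induces the identity on the finite abelian group $\theta(M)$. But it induces $-1$ on $M/3M$. Hence $\theta(M)/\theta(3M)$ is trivial, and the order $m'$ of $\theta(M)$ is prime to $3$. It follows that on $M\rtimes C$ the map $\theta$ factors through reduction modulo $mm'$. This is condition (b), and the claim is proved.

As $3$ is a unit in $\Z_\ell$ for $\ell\neq3$, the group $3\cO\rtimes C$ is dense in $\cO\rtimes C$. By Corollary \ref{pair}, $G(3\cO)<G(\cO)$ is a Grothendieck pair. Multiplication by $3$ on $\cO$ and the identity on $B$ define an isomorphism $G(\cO)\to G(3\cO)$. Its composite with the inclusion is the required endomorphism of $G=G(\cO)$.\qed

\bigskip

{\it Proof of Corollary \ref{manifold}}. We apply the reflection trick of Davis to the pair $G_1<G_0$ of Theorem \ref{main}. Let $K$ be a compact $4$-dimensional handlebody homotopy equivalent to the $2$-complex $X_1$. Let $L$ be the barycentric subdivision of a triangulation of $\partial K$. It is a flag complex, and its vertices have four colours, adjacent vertices having different colours.

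Let $L_1$ be the preimage of $L$ in the universal cover of $K$, and put $L_0=G_0\times_{G_1}L_1$. For $i=0,1$ let $W_i$ be the right-angled Coxeter group defined by the $1$-skeleton of $L_i$, and put $E_i=W_i\rtimes G_i$. Map $E_i$ onto $(\Z/2)^4$ by killing $G_i$ and sending each Coxeter generator to the basis vector of its colour. Let $P\leq E_1$ and $G\leq E_0$ be the kernels.

By \cite[Section 11.1]{D} the group $E_1$ acts properly and cocompactly on a contractible $4$-manifold, and each non-trivial point stabilizer is conjugate to the subgroup generated by the vertices of a simplex of $L_1$. These subgroups embed in $(\Z/2)^4$. So $P$ acts freely and is the fundamental group of a closed aspherical $4$-manifold.

Lift each vertex $v$ of $L$ to a vertex $s_v$ of $L_1$. For $i=0,1$ the group $E_i$ is obtained from $G_i$ by adding the involutions $s_v$ and one relation $[s_v,g_es_wg_e^{-1}]=1$ for each edge $e=vw$ of $L$. The elements $g_e$ lie in $G_1$ and do not depend on $i$. Hence
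$$E_0=E_1*_{G_1}G_0.$$
Profinite completion preserves pushouts and $\widehat G_1\to\widehat G_0$ is an isomorphism. So $\widehat E_1\to\widehat E_0$ is an isomorphism, and therefore so is $\widehat P\to\widehat G$. We have $P\neq G$, since $G_0\leq G$ and $G_0\cap E_1=G_1$. The induced splitting of $G$ is a finite graph of groups whose vertex and edge groups are isomorphic to $P$, $G_0$ or $G_1$. So $G$ is of type $F$.

It remains to see that $E_0$ is residually finite. Elements outside $W_0$ survive in $G_0$. Let $1\neq w\in W_0$, and let $\Sigma$ be the finite set of vertices occurring in a word for $w$. The action of $G_0$ on the locally finite complex $L_0$ is free. So only finitely many $g\neq1$ take a vertex of $\Sigma$ to a vertex equal or adjacent to a vertex of $\Sigma$. Choose a normal subgroup $N$ of finite index in $G_0$ containing none of them.

Let $\Theta$ be the finite simple graph on the $N$-orbits of vertices of $L_0$ in which two orbits are adjacent if they have adjacent representatives. The graph spanned by $\Sigma$ embeds in $\Theta$ as a full subgraph, so $w$ has non-trivial image in the Coxeter group $W_\Theta$. Thus $w$ survives in the quotient $W_\Theta\rtimes(G_0/N)$ of $E_0$. This quotient is finitely generated and linear, hence residually finite.\qed

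\bigskip

We end with three comments on the groups $G_n=A_n*_CB$ of Theorem \ref{main}.

\begin{rem}
\begin{enumerate}
\item[(i)] The actions of $A_n$ on $T_7$ and of $B$ on $T_3$ split these groups as finite graphs of finitely generated free groups, with $C$ inside a vertex group. So $G_n$ is such a graph of groups too, and the theorem of \cite{JL} on ascending HNN-extensions does not extend to this class. In particular $A_n$ and $B$ do not have property FA. It is their finite quotients that force them to fix a vertex in Proposition \ref{vertices}.

\item[(ii)] Since $\widehat\Lambda=\Omega$ and $\overline C\cap\Lambda=C$, the double $\Lambda*_C\Lambda$ is an $\Omega$-amalgam. The group $\Lambda$ acts freely and cocompactly on $T_3\times T_7\times T_{43}$. So by Corollary \ref{pair}, $G_0<\Lambda*_C\Lambda$ is a Grothendieck pair of groups of type $F$ with cohomological dimensions $2$ and $3$.

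\item[(iii)] Our method does not decide whether both groups of a Grothendieck pair can be hyperbolic, or whether both can be fundamental groups of closed aspherical manifolds.
\end{enumerate}
\end{rem}

\end{document}
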